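\documentclass[oneside,reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{maincorollary}[maintheorem]{Corollary}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[lem]{Definition}
\newtheorem{ex}[lem]{Example}
\theoremstyle{remark}
\newtheorem{rem}[lem]{Remark}
\numberwithin{equation}{section}

\newcommand{\A}{\mathcal A}
\newcommand{\bA}{\mathbf A}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\EE}{\mathbb E}
\newcommand{\W}{\mathcal W}
\newcommand{\K}{\mathcal K}
\newcommand{\B}{\mathcal B}
\newcommand{\PG}{\mathcal P}
\newcommand{\s}{\mathsf s}
\newcommand{\ep}{\varepsilon}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}

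\begin{document}

\title[Analyticity up to the first phase transition]{Analyticity of the pressure of matrix cocycles up to the first phase transition}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\A$ be a $1$-typical fiber-bunched cocycle over a mixing subshift of finite type. Mohammadpour and Varandas showed that the pressure of $\{t\log\|\A^n\|\}_{n\ge1}$ is analytic near $t=0$. We prove that it is analytic, with a unique and exponentially mixing equilibrium state, on an interval $(t_c,+\infty)$, $-\infty\le t_c<0$, which can end only at a phase transition. For $\SL(2,\R)$ cocycles the pressure is constant on $(-\infty,t_c]$, so it has at most one singularity. We prove the same for compactly supported random products in $\SL(2,\R)$, as conjectured by Rush, and we disprove his conjecture that there are at most $d-1$ singularities in dimension $d$. The main tool is an inducing scheme which requires no fiber bunching.
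\end{abstract}

\maketitle

\section{Introduction}

Let $(\Sigma,\sigma)$ be a topologically mixing subshift of finite type, let $\A:\Sigma\to\GL(d,\R)$ be H\"older continuous, and write $\A^n(x)=\A(\sigma^{n-1}x)\cdots\A(x)$. An invariant probability measure $\nu$ has an entropy $h_\nu$ and integrated Lyapunov exponents $\lambda_1(\nu,\A)\ge\dots\ge\lambda_d(\nu,\A)$. The pressure of the family $\{t\log\|\A^n\|\}_{n\ge1}$ is
\[
P(t)=\sup_\nu\big\{h_\nu+t\lambda_1(\nu,\A)\big\}
\]
(see \cite{CFH,CPZ}), and a measure attaining the supremum is an equilibrium state. For $d=1$ the pressure is analytic on $\R$ and the equilibrium state is always unique. We study how far this remains true for $d\ge2$.

For $t\ge0$ the family is sub-additive. If $\A$ is fiber-bunched and $1$-typical, that is, pinching and twisting in the sense of \cite{BV,AV}, then there is a unique equilibrium state by the work of Feng \cite{Feng} and Park \cite{Park}. For strongly irreducible and proximal products of independent matrices more is known. Guivarc'h and Le Page \cite{GL} proved analyticity for all $t>0$ (see also \cite{Hau}), and Piraino \cite{Pir} used their spectral gap to study the mixing of the equilibrium states.

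For $t<0$ the family is super-additive and phase transitions occur \cite{DGR,MQ}. Rush \cite{Rush1} treated one-step cocycles for small negative $t$ by perturbing the transfer operator of Park and Piraino \cite{PP}. Mohammadpour and Varandas \cite[Theorem A]{MV} extended this to $1$-typical fiber-bunched cocycles. They obtain a small $t_*>0$ such that the equilibrium state is unique and Gibbs for $t>-t_*$, and $P$ is analytic on $(-t_*,t_*)$. More recently, Rush \cite{Rush2} found, for independent products in $\SL(2,\R)$, the exact interval on which the transfer operator has a spectral gap on H\"older functions of the projective line. That interval never extends below $-1$. He conjectured that the pressure nevertheless stays analytic until it becomes constant, and that in dimension $d$ it has at most $d-1$ singularities \cite[Conjectures 1.2 and 1.3]{Rush2}.

In this paper we replace $(-t_*,t_*)$ by an interval $(t_c,+\infty)$ which is maximal for our conclusions (Theorem~\ref{thm:A}). For $\SL(2,\R)$ cocycles we describe the pressure on the whole real line (Theorem~\ref{thm:B}). Both results come from a theorem on arbitrary H\"older cocycles (Theorem~\ref{thm:C}), which also answers the question in \cite[Section 2.1]{MV} on the lower Lyapunov exponents (Corollary~\ref{cor:D}). Finally, we prove the first conjecture of Rush (Theorem~\ref{thm:E}) and disprove the second (Example~\ref{ex:many}). The Gibbs property is the one conclusion of \cite[Theorem A]{MV} that does not extend: it can fail at negative parameters arbitrarily close to $0$ while $t_c=-\infty$ (Example~\ref{ex:gibbs}).

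Our strategy follows that of Buzzi, Crovisier and Sarig for diffeomorphisms. They derive uniqueness from homoclinic relations \cite{BCS1}, and strong positive recurrence from the continuity of Lyapunov exponents along maximizing sequences \cite{BCS2}; see \cite{LY} for potentials. Przytycki and Rivera-Letelier \cite{PRL} used inducing to prove analyticity up to a freezing point for rational maps. In place of the codings used in those works, we construct Pesin sets which are defined by singular values of finite words, and whose first return maps are exactly Markov. The construction rests on a form of the avalanche principle \cite{GSch}. Together with our treatment of dimension two, it is inspired by the renewal theory of self-attracting random walks \cite{IV}.

The results are stated in Section~\ref{sec:statements}, and Section~\ref{sec:prel} collects the background. Section~\ref{sec:pesin} builds the inducing scheme. Theorems~\ref{thm:C}, \ref{thm:A}, \ref{thm:B} and \ref{thm:E} are proved, in this order, in Sections~\ref{sec:C}--\ref{sec:E}. Section~\ref{sec:ex} contains the examples.

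\section{Statement of the main results}\label{sec:statements}

Throughout, $(\Sigma,\sigma)$ is a two-sided topologically mixing subshift of finite type, $\psi:\Sigma\to\R$ is H\"older continuous, and $d\ge2$. We put
\[
F_t(\nu)=h_\nu+\int\psi\,d\nu+t\lambda_1(\nu,\A),\qquad P(t)=P(t,\psi)=\sup_\nu F_t(\nu).
\]
The case $\psi=0$ is the one above. We call $\nu$ \emph{simple} if $\lambda_1(\nu,\A)>\lambda_2(\nu,\A)$. We call it \emph{exponentially mixing} if for each $\alpha>0$ there are $C>0$ and $\rho<1$ such that all $\alpha$-H\"older $f,g$ satisfy
\[
\Big|\int f\cdot g\circ\sigma^n\,d\nu-\int f\,d\nu\int g\,d\nu\Big|\le C\rho^n\|f\|_\alpha\|g\|_\alpha\qquad(n\ge0).
\]
Fiber bunching and typicality are defined in Subsection~\ref{ss:typ}.

\subsection{Main results}

\begin{maintheorem}\label{thm:A}
Let $\A:\Sigma\to\GL(d,\R)$ be fiber-bunched and $1$-typical. There is $t_c\in[-\infty,0)$ with the following properties.
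\begin{enumerate}
\item For every $t>t_c$ there is a unique equilibrium state $\mu_t$. It is simple and exponentially mixing.
\item The functions $P(t)$ and $P'(t)=\lambda_1(\mu_t,\A)$ are real analytic on $(t_c,+\infty)$. For every H\"older $\varphi$, the map $(t,s)\mapsto P(t,\psi+s\varphi)$ is real analytic near $(t_c,+\infty)\times\{0\}$.
\item If $t_c$ is finite, then either there is no simple equilibrium state at $t_c$, or one of the maps in (2) is not differentiable at $(t_c,0)$.
\item For every $t\in\R$, at most one ergodic equilibrium state is simple.
\end{enumerate}
\end{maintheorem}

By (3), items (1) and (2) cannot both hold on a larger interval. For planar cocycles we can identify $t_c$.

\begin{maintheorem}\label{thm:B}
Assume in addition that $d=2$ and $|\det\A|\equiv1$. Then $P$ is constant on $(-\infty,t_c]$, and it is real analytic and strictly increasing on $(t_c,+\infty)$. For $t<t_c$, every equilibrium state has zero Lyapunov exponents.
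\end{maintheorem}

We now drop fiber bunching and allow a tuple $\bA=(\A_1,\dots,\A_r)$ of H\"older cocycles $\A_j:\Sigma\to\GL(d_j,\R)$, $d_j\ge2$. Write $\lambda(\nu)=(\lambda_1(\nu,\A_j))_{j\le r}$ and, for $q\in\R^r$,
\[
F_q(\nu)=h_\nu+\int\psi\,d\nu+q\cdot\lambda(\nu),\qquad P(q)=P(q,\psi)=\sup_\nu F_q(\nu).
\]
A measure is simple if it is simple for every $\A_j$. A periodic point is simple if the invariant measure on its orbit is. A sequence of invariant measures $\nu_n$ is \emph{maximizing} for $q$ if $F_q(\nu_n)\to P(q)$.

\begin{defn}
A parameter $q$ is \emph{stable} if, whenever a maximizing sequence $\nu_n$ converges weakly to a measure $\nu$, this measure is simple and $\lambda(\nu_n)\to\lambda(\nu)$.

The tuple $\bA$ is \emph{transverse} if for any two simple periodic points $p,p'$ there is $z\in W^u(p)\cap W^s(p')$ with
\begin{equation}\label{eq:transverse}
\limsup_{n\to\infty}\ \min_j\ \frac{\|\A_j^{2n}(\sigma^{-n}z)\|}{\|\A_j^n(z)\|\,\|\A_j^n(\sigma^{-n}z)\|}>0 .
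\end{equation}
\end{defn}

\begin{maintheorem}\label{thm:C}
Let $\bA$ be any tuple of H\"older cocycles.
\begin{enumerate}
\item The stable parameters form an open set. At a stable $q$, the number $m$ of ergodic equilibrium states is finite and positive. Near $q$ there are at most $m$ of them, and $P$ is the maximum of $m$ real analytic functions. If $m=1$, then $(q',s)\mapsto P(q',\psi+s\varphi)$ is real analytic near $(q,0)$ for every H\"older $\varphi$.
\item If $\bA$ is transverse, then every $q\in\R^r$ has at most one simple ergodic equilibrium state. If moreover $q$ is stable, the equilibrium state is unique and exponentially mixing.
\item A parameter $q\in(0,\infty)^r$ is stable if and only if all its equilibrium states are simple.
\item If $q$ has a simple equilibrium state and $(q',s)\mapsto P(q',\psi+s\varphi)$ is differentiable at $(q,0)$ for every H\"older $\varphi$, then $q$ is stable.
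\end{enumerate}
\end{maintheorem}

\subsection{Applications}

The first item below answers the question of \cite{MV}: no condition beyond $1$-typicality is needed. For $k\le s\le k+1\le d$, Falconer's singular value function is $\varphi^s(M)=\|M^{\wedge k}\|^{k+1-s}\|M^{\wedge(k+1)}\|^{s-k}$.

\begin{maincorollary}\label{cor:D}
Let $\A:\Sigma\to\GL(d,\R)$ be fiber-bunched.
\begin{enumerate}
\item If $\A$ is $1$-typical, all the functions $t\mapsto\lambda_i(\mu_t,\A)$, $1\le i\le d$, are real analytic near $0$.
\item If $\A$ is typical, the pressure of $\{\log\varphi^s(\A^n)\}_{n\ge1}$ is real analytic in $s\in(0,d)\setminus\Z$, and its unique equilibrium state is exponentially mixing.
\end{enumerate}
\end{maincorollary}

The idea behind Theorem~\ref{thm:B} also works when infinitely many matrices are allowed. It gives \cite[Conjecture 1.2]{Rush2}.

\begin{maintheorem}\label{thm:E}
Let $g_1,g_2,\dots$ be independent matrices in $\SL(2,\R)$ whose common law is compactly supported, strongly irreducible and proximal. Put
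\[
k(t)=\lim_{n\to\infty}\frac1n\log\EE\|g_n\cdots g_1\|^t,\qquad t_0=\inf\{t:\ k(t)>\inf k\}.
\]
Then $k$ is real analytic on $\R\setminus\{t_0\}$.
\end{maintheorem}

\section{Preliminaries}\label{sec:prel}

\subsection{Notation}
The metric on $\Sigma$ is $d(x,y)=2^{-\min\{|i|:\,x_i\ne y_i\}}$. Fix $\theta>0$ and $\kappa\ge1$ such that every $\A_j$ is $\theta$-H\"older and $\|\A_j^{\pm1}\|\le e^\kappa$. When a tuple is given, we write $\A$ for any one of its members. For integers $a\le b$ and a function $f$ on $\Sigma$, set
\[
x[a,b)=x_a\dots x_{b-1},\qquad \A_x[a,b]=\A^{b-a}(\sigma^ax),\qquad S_xf[a,b]=\sum_{a\le i<b}f(\sigma^ix).
\]
If $f$ is H\"older and $x[a,b)=y[a,b)$, then $S_xf[a,b]-S_yf[a,b]$ is bounded independently of $x,y,a,b$. The letters $C,c$ denote positive constants which may change from line to line.

The maps $\nu\mapsto h_\nu$ and $\nu\mapsto\lambda_1(\nu,\A)$ are upper semi-continuous and respect ergodic decompositions. Put $\phi_N=\frac1N\log\|\A^N\|$. Cutting $[a,b]$ into blocks of length $N$ in the $N$ possible ways and averaging gives
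\begin{equation}\label{eq:major}
\log\|\A_x[a,b]\|\le S_x\phi_N[a,b]+2\kappa N .
\end{equation}
We shall also use the identity
\begin{equation}\label{eq:tele}
\A_y[a,b]-\A_x[a,b]=\sum_{a\le i<b}\A_y[i+1,b]\big(\A(\sigma^iy)-\A(\sigma^ix)\big)\A_x[a,i].
\end{equation}

\subsection{Singular values}
For invertible matrices put
\[
\Gamma(M)=2\log\|M\|-\log\|M^{\wedge2}\|,\qquad \ell(M',M)=\log\frac{\|M'\|\,\|M\|}{\|M'M\|}.
\]
Thus $e^{-\Gamma(M)}$ is the ratio of the second singular value to the first, and
\begin{equation}\label{eq:gap}
\Gamma(M'M)\ge\Gamma(M')+\Gamma(M)-2\ell(M',M).
\end{equation}
For $a\le b\le c$, let $\ell_x(a,b,c)$ be the maximum of $\ell(\A_x[b,c],\A_x[a,b])$ over the tuple. It lies between $0$ and $2\kappa\min\{b-a,c-b\}$. Choose unit vectors $u(M),v(M)$ with $Mv(M)=\|M\|u(M)$. Then
\begin{equation}\label{eq:rankone}
\big\|M/\|M\|-u(M)v(M)^*\big\|=e^{-\Gamma(M)}.
\end{equation}
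Distances between unit vectors are measured up to sign.

\begin{lem}\label{lem:dir}
Let $\gamma>0$, $E\ge0$, $a\le-k\le0$ and $b\ge k$. Put $\eta=C_0e^{E-\gamma k}$, where $C_0=2e^{2\kappa}/(1-e^{-\gamma})$.
\begin{enumerate}
\item If $\Gamma(\A_y[0,i])\ge\gamma i-E$ for $k\le i\le b$, then $v(\A_y[0,b])$ is within $\eta$ of $v(\A_y[0,k])$.
\item If $\Gamma(\A_y[-i,0])\ge\gamma i-E$ for $k\le i\le-a$, then $u(\A_y[a,0])$ is within $\eta$ of $u(\A_y[-k,0])$.
\item If both hypotheses hold for the whole tuple, then $|e^{-\ell_y(a,0,b)}-e^{-\ell_y(-k,0,k)}|\le6\eta$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\|B^{\pm1}\|\le e^\kappa$. The component of $u(MB)=MBv(MB)/\|MB\|$ orthogonal to $u(M)$ has norm at most $e^{2\kappa-\Gamma(M)}$. So these two vectors are within $2e^{2\kappa-\Gamma(M)}$ of each other. Summing over $i$ gives (2), and transposing gives (1). By \eqref{eq:rankone}, $e^{-\ell(M',M)}$ is within $e^{-\Gamma(M)}+e^{-\Gamma(M')}$ of $|\langle v(M'),u(M)\rangle|$. This gives (3).
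\end{proof}

\begin{lem}\label{lem:tri}
Let $g_1,\dots,g_n$ be $2\times2$ matrices with $|\det g_i|=1$ and $\|g_i\|\le e^\kappa$, and put $G_i=g_i\cdots g_1$. If $\ep>0$ and a unit vector $u$ satisfies $\|G_iu\|\ge e^{\ep i}$ for $i\le n$, then $\|G_n\|\le C(\ep,\kappa)\|G_nu\|$.
\end{lem}

\begin{proof}
In orthonormal frames whose first vectors are parallel to the $G_iu$, the $g_i$ are upper triangular. The diagonal entries of $G_n$ have moduli $\|G_nu\|^{\pm1}$. Its remaining entry has modulus at most $e^\kappa\|G_nu\|\sum_{0\le i<n}\|G_iu\|^{-1}\|G_{i+1}u\|^{-1}$.
\end{proof}

\subsection{A maximal inequality}
The following is a standard covering argument.

\begin{lem}\label{lem:max}
Let $G_x[a,b]=G_{\sigma^ax}[0,b-a]$ be continuous in $x$. Assume that $G\ge-E$ for some $E\ge0$, and that $G_x[a,c]\ge G_x[a,b]+G_x[b,c]$. Then for every invariant $\nu$, every $\alpha>0$ and every $k\ge1$,
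\[
\nu\big\{x:\ G_x[a,b]\ge\alpha(b-a)\text{ for some }a\le0\le b,\ b-a\ge k\big\}\le\frac6\alpha\Big(\bar G+\frac Ek\Big),
\]
where $\bar G=\lim\frac1n\int G_x[0,n]\,d\nu$.
\end{lem}

\begin{proof}
It suffices to bound the set $B$ obtained by also requiring $b-a\le k'$, for arbitrary $k'$. Each $i\in[0,n)$ with $\sigma^ix\in B$ lies in an interval $[a,b]\subset[-k',n+k']$ with $b-a\ge k$ and $G_x[a,b]\ge\alpha(b-a)$. By Vitali's lemma, some disjoint subfamily has total length at least one sixth of the number of these $i$. Hence
\[
G_x[-k',n+k']\ge\frac\alpha6\,S_x1_B[0,n]-E\Big(\frac{n+2k'}k+1\Big).
\]
Integrate, divide by $n$, and let $n\to\infty$.
\end{proof}

\subsection{Typical cocycles}\label{ss:typ}
We use the definitions of \cite{MV}. A $\theta$-H\"older cocycle is \emph{fiber-bunched} if $\|\A(x)\|\|\A(x)^{-1}\|<2^\theta$ for all $x$. This includes the \emph{one-step} cocycles, which depend only on $x_0$, because for them $\theta$ is arbitrary. For a fiber-bunched cocycle the holonomies $H^{s/u}_{y\leftarrow x}=\lim_{n\to\pm\infty}\A^n(y)^{-1}\A^n(x)$ exist for $y\in W^{s/u}(x)$.

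Such a cocycle is \emph{$1$-typical} if there are a periodic point $p_0$, of period $n_0$, and a homoclinic point $z_0$ of $p_0$ with two properties:
\begin{itemize}
\item the eigenvalues of $\A^{n_0}(p_0)$ are simple and have distinct moduli;
\item if $v_1,\dots,v_d$ are its eigenvectors and $H=H^s_{p_0\leftarrow z_0}H^u_{z_0\leftarrow p_0}$, then $\{Hv_i\}_{i\in I}\cup\{v_j\}_{j\in J}$ is linearly independent whenever $|I|+|J|\le d$.
\end{itemize}
It is \emph{typical} if all $\A^{\wedge k}$, $1\le k<d$, have these properties for the same pair $(p_0,z_0)$.

For a word $I$ of length $n$ put $\|\A(I)\|=\max_{[I]}\|\A^n\|$. If $x,y\in[I]$, the holonomies give $\A^n(y)=H\A^n(x)H'$ with $H^{\pm1},H'^{\pm1}$ uniformly bounded. We refer to this as \emph{bounded distortion}; it passes to exterior powers. We need three known results.

\begin{itemize}
\item[(T1)] \cite[Theorem E and Section 4]{Park} If $\A$ is $1$-typical, there are $c,k>0$ such that any words $I,J$ can be joined by a word $K$, $|K|\le k$, with $\|\A(IKJ)\|\ge c\|\A(I)\|\|\A(J)\|$. If $\A$ is typical, one word $K$ serves for all exterior powers.
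\item[(T2)] \cite[Theorem 5.5]{Feng} Let $w$ be a positive function of words with $w(IJ)\le w(I)w(J)$, which has the joining property in (T1). Then the sub-additive potential $\log w$ has a unique equilibrium state $\mu$. It is ergodic, and $\mu[I]\asymp e^{-|I|P}w(I)$, where $P$ is the pressure.
\item[(T3)] Let $\A$ be $1$-typical and let $\mu_0$ be the equilibrium state of $\psi$. The exponents of $\mu_0$ are distinct \cite{AV}. For all $k$ and $\delta>0$, the set where $|\frac1n\log\|(\A^n)^{\wedge k}\|-\lambda_1(\mu_0,\A^{\wedge k})|\ge\delta$ has $\mu_0$-measure at most $Ce^{-cn}$ \cite[Theorem 1.5(5)]{GS}.
\end{itemize}

\subsection{Countable full shifts}
Let $\W$ be a countable alphabet. Call $f:\W^\N\to\R$ \emph{locally H\"older} if it oscillates by at most $C\rho^m$ on cylinders of length $m\ge1$, for some $\rho<1$. Its pressure $\PG(f)$ has the following properties; see \cite[Chapter 2]{MU} and \cite{Sar,BS}.

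\begin{itemize}
\item[(S1)] $\PG(f)$ is the supremum of $h_\eta+\int f\,d\eta$ over the ergodic measures $\eta$ which use finitely many letters. It is finite if and only if $\sum_{e\in\W}\exp\sup_{[e]}f<\infty$.
\item[(S2)] If $\PG(f)$ is finite, there is a unique invariant Gibbs measure $\eta_f$. It is ergodic and charges every cylinder. Every invariant $\eta$ with $f\in L^1(\eta)$ has $h_\eta+\int f\,d\eta\le\PG(f)$, with equality if and only if $\eta=\eta_f$.
\item[(S3)] In that case the transfer operator on bounded H\"older functions has $e^{\PG(f)}$ as a simple eigenvalue, and the rest of its spectrum lies in a smaller disc. The logarithm of the Jacobian of $\eta_f$ is locally H\"older.
\end{itemize}

\section{Pesin sets with the Markov property}\label{sec:pesin}

In this section $\bA$ is any tuple of H\"older cocycles. Fix $\gamma\in(0,1]$ and $N\ge1$, and put
\[
m_0=\Big\lceil\frac{2\kappa}\gamma\Big\rceil,\quad
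\ep=\min\Big\{\frac\gamma4,\frac{\theta\log2}{2m_0}\Big\},\quad
c_0=\frac2{\theta\log2},\quad
\ep_1=\frac{\ep}{20(1+4\kappa c_0)}.
\]
For each member of the tuple write $\phi=\phi_N$ and
\[
\Delta_x[a,b]=S_x\phi[a,b]-\log\|\A_x[a,b]\|\ge-2\kappa N .
\]
Note that $\Delta_x[a,c]=\Delta_x[a,b]+\Delta_x[b,c]+\ell(\A_x[b,c],\A_x[a,b])$.

\subsection{The Markov property}
Define the \emph{score} of an interval by
\[
\s_x[a,b]=\min_{\A\in\bA}\ \min\Big\{\ep(b-a)-\Delta_x[a,b],\ \tfrac12\big(\Gamma(\A_x[a,b])-\gamma(b-a)\big)\Big\}.
\]
By \eqref{eq:gap},
\begin{equation}\label{eq:score}
\s_x[a,c]\ge\s_x[a,b]+\s_x[b,c]-\ell_x(a,b,c).
\end{equation}
Let $\s^*_x[a,b]$ be the minimum of $\s_y[a,b]$ over all $y$ with $y[a,b)=x[a,b)$. It depends only on the word $x[a,b)$. Since $\s_x[a,b]\ge-2\kappa(b-a)$, lengthening an interval by $h$ lowers $\s^*$ by at most $4\kappa h$.

Let $L$ be so large that $D=\ep L/4$ satisfies $12C_0e^{-\gamma L}\le e^{-D}$. Let $R=R_L$ be the closed set of points $x$ such that
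\begin{itemize}
\item[(R1)] $\s_x^*[a,b]\ge D+2$ whenever $a\le0\le b$ and $b-a\ge L$;
\item[(R2)] $\ell_y(-L,0,L)\le D$ whenever $y[-L,L)=x[-L,L)$.
\end{itemize}
By (R1), every ergodic measure which charges $R$ is simple.

\begin{lem}\label{lem:markov}
Let $x,z\in R$ agree on $[-L,L)$. Let $w$ be their \emph{splice}, equal to $x$ on $(-\infty,L)$ and to $z$ on $[-L,\infty)$.
\begin{enumerate}
\item For $a\le-L$ and $b\ge L$ we have $\ell_w(a,0,b)\le D+1$ and
\[
\s^*_w[a,b]\ge\s^*_x[a,0]+\s^*_z[0,b]-D-1.
\]
\item $w\in R$. For $n\le0$, $\sigma^nw\in R$ if and only if $\sigma^nx\in R$. For $n\ge0$, $\sigma^nw\in R$ if and only if $\sigma^nz\in R$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $y[a,b)=w[a,b)$. By (R1) for $x$ and $z$, Lemma~\ref{lem:dir} applies to $y$ with $k=L$ and $E=0$. With (R2), it gives $e^{-\ell_y(a,0,b)}\ge e^{-D}/2$. Now (1) follows from \eqref{eq:score}.

Item (1) gives (R1) for $w$ when $a\le-L$ and $b\ge L$. On any other interval around $0$, the point $w$ agrees with $x$ or with $z$. Hence $w\in R$.

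Let $n\le0$. Condition (R2) at time $n$ involves only coordinates where $w$ and $x$ agree. So does (R1) for an interval $[a,b]\ni n$ with $b\le L$. If $b>L$, the interval contains $0$, and the inequality in (R1) holds for both points because both lie in $R$. The case $n\ge0$ is symmetric.
\end{proof}

\subsection{Distortion}
For $x\in R$, Lemma~\ref{lem:dir} shows that $u(\A_x[-m,0])$ converges, up to sign, to a unit vector $u(x)$, with error $O(e^{-\gamma m})$. By \eqref{eq:rankone}, every limit of the normalized matrices $\A_x[-m,0]$ has image $\R u(x)$. Hence $\A^n(x)u(x)$ is parallel to $u(\sigma^nx)$ whenever $\sigma^nx\in R$. Lemma~\ref{lem:markov}(1), with $x=z$ and $a\to-\infty$, gives
\begin{equation}\label{eq:top}
\|\A^n(x)u(x)\|\ge c\|\A^n(x)\|\qquad(x\in R,\ n\ge0),
\end{equation}
the case $n<L$ being trivial.

\begin{lem}\label{lem:dist}
There are $k_0\ge L$, $C>0$ and $\rho<1$ with the following property. If $n\ge1$, $k\ge k_0$, and $x,y\in R\cap\sigma^{-n}R$ agree on $[-k,n+k)$, then
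\[
\big|\log\|\A^n(x)u(x)\|-\log\|\A^n(y)u(y)\|\big|\le C\rho^k .
\]
\end{lem}

\begin{proof}
We first show that for $y\in R$ and $0\le i\le n$,
\begin{equation}\label{eq:temper}
e^{S_y\phi[0,i]}\,\frac{\|\A_y[i,n]\|}{\|\A_y[0,n]\|}\le Ce^{\ep m_0i}.
\end{equation}
Put $m=m_0i+L$. By \eqref{eq:major} and (R1), the left side is at most $Ce^{\Delta_y[0,n]}\le Ce^{\ep n}$. This settles the case $n\le m$. For $n\ge m$ put $B=\A_y[0,i]^{-1}$. By \eqref{eq:rankone} and Lemma~\ref{lem:dir}(1),
\[
\frac{\|\A_y[i,n]\|}{\|\A_y[0,n]\|}=\big\|B^*v(\A_y[0,m])\big\|+O(e^{\kappa i-\gamma m}).
\]
So the left side of \eqref{eq:temper} differs from its value at $n=m$ by $O(e^{2\kappa i-\gamma m})=O(1)$. This proves \eqref{eq:temper}.

Now use \eqref{eq:tele} on $[0,n]$. For $i\le n/2$ we have $\|\A_x[0,i]\|\le Ce^{S_y\phi[0,i]}$. By \eqref{eq:temper}, the $i$-th term therefore has norm at most $C2^{-\theta(k+i)}e^{\ep m_0i}\|\A^n(y)\|$. For $i>n/2$, the transposed argument at $\sigma^nx\in R$ gives the same bound with $n-i$ and $x$ in place of $i$ and $y$. Since $e^{\ep m_0}<2^\theta$,
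\begin{equation}\label{eq:close}
\|\A^n(x)-\A^n(y)\|\le C2^{-\theta k}\max\{\|\A^n(x)\|,\|\A^n(y)\|\}.
\end{equation}

Next let $m\le k$. By \eqref{eq:tele}, the normalizations of $\A_x[-m,0]$ and $\A_y[-m,0]$ differ by at most $Ce^{2\kappa m}2^{-\theta(k-m)}$. They are within $Ce^{-\gamma m}$ of matrices of rank one and norm one, with images $\R u(x)$ and $\R u(y)$. Taking for $m$ a small fixed fraction of $k$, we find that $u(x)$ and $u(y)$ are exponentially close in $k$. Together with \eqref{eq:top} and \eqref{eq:close}, this proves the lemma for large $k$.
\end{proof}

\subsection{The induced system}
A \emph{box} is a set $Y=\{x\in R:\ x[-k_0,k_0)=I\}$, where $I$ is a word. There are finitely many boxes. Given one, let $\tau$ be the first return time to $Y$, and let
\[
\W=\{x[0,\tau(x)):\ x\in Y,\ \tau(x)<\infty\}.
\]
Let $X\subset Y$ be the set of points which return infinitely often in both directions.

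\begin{lem}\label{lem:code}
Suppose that $x,y\in Y\cap\sigma^{-n}Y$ and $x[0,n)=y[0,n)$. Then $x$ and $y$ visit the same boxes at the same times in $[0,n]$. Moreover, concatenation is a bijection $\W^\Z\to X$ which conjugates the shift to the first return map.
\end{lem}

\begin{proof}
One obtains $y$ from $x$ by a splice at time $0$ and a splice at time $n$. So the first claim follows from Lemma~\ref{lem:markov}(2). By repeated splicing, any finite string of letters of $\W$ is read along an orbit which lies in $Y$ at all junctions. As $Y$ is closed, the same holds for bi-infinite strings. By the first claim there are no other visits to $Y$.
\end{proof}

On $X$ define $\Psi(x)=S_x\psi[0,\tau(x)]$ and $\Phi=(\Phi_j)_{j\le r}$, where $\Phi_j(x)=\log\|\A_j^{\tau(x)}(x)u_j(x)\|$. If two points have the same letters in positions $-m,\dots,m$, with $m\ge0$, they agree on $[-k_0-m,\tau+k_0+m)$. By Lemma~\ref{lem:dist}, the values of $\Psi$ and $\Phi$ at these points differ by $O(\rho^m)$ for some $\rho<1$. Sinai's lemma \cite[Lemma 1.6]{Bow} then applies, since its proof does not use finiteness of the alphabet. After adding coboundaries of bounded functions, we may thus regard $\Psi$ and $\Phi_j$ as locally H\"older functions on $\W^\N$. They are $O(\tau)$. Put
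\[
f_{q,\zeta}=\Psi+q\cdot\Phi-\zeta\tau .
\]

Inducing gives a bijection $\nu\mapsto\bar\nu$ from the ergodic measures which charge $Y$ to the ergodic measures on $\W^\N$ with $\int\tau\,d\bar\nu<\infty$. By \eqref{eq:top}, the Birkhoff sums of $\Phi_j$ equal $\log\|\A_j^n\|+O(1)$ at return times $n$. The formulas of Kac and Abramov therefore give
\begin{equation}\label{eq:abramov}
h_{\bar\nu}+\int f_{q,\zeta}\,d\bar\nu=\frac{F_q(\nu)-\zeta}{\nu(Y)} .
\end{equation}

\subsection{The measure of the Pesin sets}
Call an invariant measure \emph{adapted} (to $\gamma$ and $N$) if almost all of its ergodic components $\nu'$ satisfy, for every member of the tuple,
\[
\lambda_1(\nu',\A)-\lambda_2(\nu',\A)\ge3\gamma,\qquad\int\phi\,d\nu'-\lambda_1(\nu',\A)\le\ep_1/2 .
\]
Any finite set of simple ergodic measures is adapted to some $\gamma$ and $N$.

\begin{prop}\label{prop:mass}
Let $\nu$ be adapted. Suppose that $\nu_n\to\nu$ and $\lambda(\nu_n)\to\lambda(\nu)$. Then $\nu(R_L)\to1$ as $L\to\infty$. Moreover, $\nu_n(Y)\to\nu(Y)$ for every box $Y$ of every $R_L$.
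\end{prop}

\begin{proof}
Let $B_k$ be the set of $x$ such that $\s^*_x[a,b]<\frac9{10}\ep(b-a)$ for some $a\le0\le b$ with $b-a\ge k$. We claim that
\begin{equation}\label{eq:tight}
\lim_{k\to\infty}\limsup_{n\to\infty}\nu_n(B_k)=0 .
\end{equation}
It is enough to treat one member of the tuple. For $K\ge1$ put $g_K(x)=\frac1KS_x\phi[0,K]$, $\phi'_K=\frac1K\log\|(\A^K)^{\wedge2}\|$, and
\[
f_K=(g_K-\phi_K-\ep_1/2)^++(3\gamma+\phi_K'-2g_K)^+ .
\]
Since $\nu$ is adapted, $f_K\to0$ boundedly and $\nu$-almost everywhere. The family
\[
G_x[a,b]=S_x(\phi_K+f_K)[a,b]-\log\|\A_x[a,b]\|\ \ge\ S_xf_K[a,b]-2\kappa K
\]
satisfies the hypotheses of Lemma~\ref{lem:max}. Its mean $\bar G$ under $\nu_n$ converges to
\[
\int(\phi_K+f_K)\,d\nu-\lambda_1(\nu,\A),
\]
which tends to $0$ as $K\to\infty$. So \eqref{eq:tight} will follow once we show that, for $l=b-a$ large in terms of $K$,
\begin{equation}\label{eq:robust}
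G_x[a,b]<\ep_1l/4\quad\Longrightarrow\quad\s^*_x[a,b]\ge\tfrac9{10}\ep l .
\end{equation}

In proving this we let constants depend on $K$. The Birkhoff sums of $g_K$ and $\phi$ differ by $O(1)$. So for large $l$ the hypothesis of \eqref{eq:robust} gives
\[
\Delta_x[a,b]\le\ep_1l,\qquad S_x(2\phi-\phi'_K)[a,b]\ge2\gamma l .
\]
Put $m=\lceil c_0\ep_1l\rceil$ and $[a',b']=[a+m,b-m]$. Then $\Delta_x[a',b']\le\ep_1l+4\kappa N$. Let $y[a,b)=x[a,b)$. We have $2^{-\theta m}\le e^{-2\ep_1l}$, so \eqref{eq:major} and \eqref{eq:tele} give
\[
\|\A_y[a',b']-\A_x[a',b']\|\le C2^{-\theta m}e^{S_x\phi[a',b']}\le\tfrac12\|\A_x[a',b']\| .
\]
Consequently $\Delta_y[a,b]\le\ep_1l+4\kappa m+C\le\ep l/10$. Applying \eqref{eq:major} to $\A^{\wedge2}$, we also get
\[
\Gamma(\A_y[a,b])\ge S_y(2\phi-\phi_K')[a,b]-2\Delta_y[a,b]-C\ge(\gamma+2\ep)l .
\]
This proves \eqref{eq:robust}, and hence \eqref{eq:tight}. The constant sequence gives $\nu(B_k)\to0$ as well.

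If $L$ is large and $x\notin B_L$, then (R1) holds. So does (R2), because $\Delta_y[-L,L]\le\ep L/5$ implies $\ell_y(-L,0,L)\le\ep L/5+4\kappa N\le D$. Thus $\nu(R_L)\to1$.

Finally, let $Y^{(k)}\supset Y$ be defined by imposing (R1) only for $b-a\le k$. This set is open and closed, and $Y^{(k)}\setminus Y\subset B_k$ for large $k$. So $\nu_n(Y)\to\nu(Y)$ by \eqref{eq:tight}.
\end{proof}

\subsection{Connecting two boxes}

\begin{lem}\label{lem:connect}
Let $\bA$ be transverse. Let $Y,Y'$ be boxes, and let $p\in Y$ and $p'\in Y'$ have a common period $\pi\ge L$. For each $i\in\{0,1\}$ there is $n>0$ with $n\equiv i\pmod\pi$ and $Y\cap\sigma^{-n}Y'\ne\emptyset$.
\end{lem}

\begin{proof}
Both points are simple. Take $z\in W^u(p)\cap W^s(\sigma^{-i}p')$ satisfying \eqref{eq:transverse}, and let the upper limit there exceed $3c_1>0$. Choose $a_0<0<b_0$, congruent to $0$ and $i$ modulo $\pi$, so that $z$ agrees with $p$ on $(-\infty,a_0)$ and with $\sigma^{-i}p'$ on $[b_0,\infty)$.

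By Lemma~\ref{lem:markov}(1) at time $-\pi$, we have $\s_p^*[a-\pi,0]\ge\s^*_p[a,0]+1$ for $a\le-L$. Thus $\s^*_z[a,a_0]\to\infty$ as $a\to-\infty$. Likewise $\s^*_z[b_0,b]\to\infty$ as $b\to\infty$. The same then holds for $\s_z^*[a,0]$ and $\s_z^*[0,b]$. In particular, these are bounded below by some $-E/2$.

Choose $k$ with $e^{-\ell_z(-k,0,k)}\ge3c_1$ and $6C_0e^{E-\gamma k}\le c_1$. Then choose $k'\ge k$ so that $e^{-\ell_y(-k,0,k)}\ge2c_1$ whenever $y$ agrees with $z$ on $[-k',k')$. Let $a\le0\le b$ and $y[a,b)=z[a,b)$. If $\min\{-a,b\}\ge k'$, Lemma~\ref{lem:dir} gives $\ell_y(a,0,b)\le-\log c_1$. Otherwise $\ell_y(a,0,b)\le2\kappa k'$. By \eqref{eq:score},
\[
\s^*_z[a,b]\ge\s^*_z[a,0]+\s^*_z[0,b]-C .
\]
For $a_0\le b<0$ we have $\s^*_z[a,b]\ge\s^*_z[a,a_0]-4\kappa|a_0|$. Hence $\s_z^*[a,b]\to\infty$ as $a\to-\infty$, uniformly in $b\ge a_0$.

On intervals with $b\le a_0$, the point $z$ agrees with $p$. It follows that $\sigma^{a_0-h\pi}z\in Y$ for all large $h$. Symmetrically, $\sigma^{b_0+h\pi}z\in Y'$ for all large $h$.
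\end{proof}

\section{Proof of Theorem \ref{thm:C}}\label{sec:C}

\begin{lem}\label{lem:one}
Let $q\in\R^r$ and let $Y$ be a box. At most one ergodic equilibrium state $\mu$ charges $Y$. If it exists, then $\PG(f_{q,P(q)})=0$ and $\bar\mu$ is the Gibbs measure of $f_{q,P(q)}$. Moreover, $\mu$ charges every box that some orbit visits between two visits to $Y$.
\end{lem}

\begin{proof}
By (S1) and \eqref{eq:abramov}, $\PG(f_{q,P(q)})\le0$. The measure $\bar\mu$ attains the value $0$, so it is the Gibbs measure by (S2). It charges every letter, and the last claim follows from Lemma~\ref{lem:code}.
\end{proof}

\subsection{Stable parameters}
We prove item (1). Let $q$ be stable and let $\mathcal E$ be its set of equilibrium states. By upper semi-continuity of the entropy, every limit of a maximizing sequence lies in $\mathcal E$. So $\mathcal E$ is nonempty and compact, and $\lambda$ is continuous on it.

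On $\mathcal E$, the gap $2\lambda_1(\cdot,\A)-\lambda_1(\cdot,\A^{\wedge2})$ is positive and lower semi-continuous. It is therefore at least $3\gamma$ for some $\gamma\in(0,1]$. By Dini's theorem, $\int\phi_{2^n}\,d\nu$ decreases to $\lambda_1(\nu,\A)$ uniformly on $\mathcal E$. Almost all ergodic components of a measure in $\mathcal E$ lie in $\mathcal E$. So we can fix $N$ such that all of $\mathcal E$ is adapted. Proposition~\ref{prop:mass} now applies to every convergent maximizing sequence.

\smallskip\noindent\emph{Finiteness.}
Otherwise there is a convergent sequence of distinct ergodic equilibrium states. Its limit charges some box, and then so do all but finitely many of its terms. This contradicts Lemma~\ref{lem:one}. Thus $\mathcal E$ is the convex hull of ergodic measures $\mu^1,\dots,\mu^m$. Fix $L$ and boxes $Y_i$ with $\mu^i(Y_i)>0$. By Proposition~\ref{prop:mass} and compactness, there is $\delta>0$ such that
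\begin{equation}\label{eq:local}
F_q(\nu)>P(q)-\delta\quad\Longrightarrow\quad\nu(Y_1\cup\dots\cup Y_m)>0 .
\end{equation}

\smallskip\noindent\emph{Exponential tails.}
Induce on $Y_i$ and put $Z_n=\sum_{e\in\W,\,|e|=n}\exp\sup_{[e]}f_{q,0}$. We claim that
\begin{equation}\label{eq:tail}
\limsup_{n\to\infty}\frac1n\log Z_n<P(q).
\end{equation}
If $Z_n>0$, take the Bernoulli measure on the letters of length $n$ whose weights are proportional to the terms of $Z_n$. By \eqref{eq:abramov}, it comes from an ergodic measure $\nu_n$ with $\nu_n(Y_i)=1/n$ and $nF_q(\nu_n)\ge\log Z_n-C$.

If \eqref{eq:tail} fails, a subsequence of $(\nu_n)$ is maximizing and converges to some $\nu\in\mathcal E$. Choose $l$ with $\nu(Y_l)>0$. Along the subsequence $\nu_n(Y_l)\to\nu(Y_l)$, so $l\ne i$. For large $n$, a $\nu_n$-typical orbit visits $Y_l$ between two visits to $Y_i$. By Lemma~\ref{lem:one}, $\mu^i$ charges $Y_l$, and so $\mu^i=\mu^l$. This contradiction proves \eqref{eq:tail}.

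\smallskip\noindent\emph{Analyticity.}
Given a H\"older function $\varphi$, let $f_{q',s,\zeta}$ be the induced potential with $\psi+s\varphi$ in place of $\psi$. Split its transfer operator according to the length $n$ of the letter. The $n$-th part is entire in $(q',s,\zeta)$. Near $(q,0,P(q))$ its norm is at most
\[
C_\varphi Z_ne^{-nP(q)}\exp\big(Cn(|q'-q|+|\zeta-P(q)|)+C_\varphi n|s|\big).
\]
By \eqref{eq:tail}, the operator is holomorphic on a neighborhood of this point whose size in $(q',\zeta)$ does not depend on $\varphi$. By (S3) and analytic perturbation theory, $\PG(f_{q',s,\zeta})$ is real analytic there. Its derivative in $\zeta$ is at most $-1$, since $\tau\ge1$.

The equation $\PG(f_{q',s,\zeta})=0$ thus has an analytic solution $\zeta=P_i(q',s)$ near $U\times\{0\}$, where $U$ is a neighborhood of $q$ independent of $\varphi$. Under the corresponding Gibbs measure, $\tau$ has exponential tails. By (S2) and \eqref{eq:abramov}, $P_i(q',s)$ is the maximum of $F_{q'}(\nu)+s\int\varphi\,d\nu$ over the ergodic measures which charge $Y_i$, and exactly one of them attains it. For $s=0$ call this measure $\mu^i_{q'}$. It is simple, and
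\[
\nabla P_i(q',0)=\Big(\lambda(\mu^i_{q'}),\int\varphi\,d\mu^i_{q'}\Big).
\]
Shrink $U$ so that $|F_{q'}-F_q|<\delta/4$ for $q'\in U$. Then \eqref{eq:local} gives $P(q',\psi+s\varphi)=\max_iP_i(q',s)$ for small $s$. It also shows that every ergodic equilibrium state at $q'$ is one of the $\mu^i_{q'}$.

\smallskip\noindent\emph{Openness.}
Let $\nu_n\to\nu$ be maximizing for $q'\in U$, and let $\lambda_\infty$ be a limit point of $\lambda(\nu_n)$. For every $\xi\in\R^r$ and every H\"older $\varphi$,
\begin{equation}\label{eq:subgrad}
P(q'+s\xi,\psi+s\varphi)\ge P(q')+s\Big(\xi\cdot\lambda_\infty+\int\varphi\,d\nu\Big).
\end{equation}
Letting $s\downarrow0$, we get
\[
\xi\cdot\lambda_\infty+\int\varphi\,d\nu\le\max_i\Big(\xi\cdot\lambda(\mu_{q'}^i)+\int\varphi\,d\mu^i_{q'}\Big).
\]
H\"older functions are dense in $C(\Sigma)$. By the Hahn--Banach theorem, $(\lambda_\infty,\nu)$ is therefore a convex combination of the pairs $(\lambda(\mu^i_{q'}),\mu^i_{q'})$. Hence $\nu$ is simple and $\lambda_\infty=\lambda(\nu)$. So $q'$ is stable, and (1) is proved.

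\subsection{Uniqueness and mixing}
We prove item (2). Let $\mu,\mu'$ be simple ergodic equilibrium states at $q$. Choose $\gamma,N$ so that both are adapted, and then $L$ so that they charge boxes $Y,Y'$. These boxes contain periodic points by Lemma~\ref{lem:code}. By Lemma~\ref{lem:connect} and a splice, some orbit goes from $Y$ to $Y'$ and back. Lemma~\ref{lem:one} gives $\mu(Y')>0$, and then $\mu=\mu'$.

If $q$ is stable, it follows that $m=1$. Lemma~\ref{lem:connect}, with $Y=Y'=Y_1$, $p=p'$ and $i=1$, shows that the values of $\tau$ have greatest common divisor $1$. By (S3) and \eqref{eq:tail}, the tower of height $\tau$ over $(\W^\N,\bar\mu)$ is an aperiodic Young tower with exponential tails. By \cite[Theorem 3]{You}, correlations between H\"older functions and bounded functions on the tower decay exponentially.

A point of the tower determines $(x_i)_{i\ge0}$, and H\"older functions of these coordinates lift to H\"older functions on the tower. Given H\"older $f,g$ on $\Sigma$, approximate them by functions of $x[-k,k)$, and compose with $\sigma^k$. The errors are exponentially small in $k$, and the H\"older norms grow at most exponentially in $k$. Taking for $k$ a small fixed fraction of $n$ gives exponential mixing.

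\subsection{Criteria for stability}
Let $q\in(0,\infty)^r$ and let $\nu_n\to\nu$ be maximizing. Each term of $F_q$ is upper semi-continuous, and $\lim F_q(\nu_n)\ge F_q(\nu)$. So each term converges to its value at $\nu$, and $\nu$ is an equilibrium state. This proves the sufficiency in (3). The necessity follows by considering constant sequences.

For (4), let $\mu$ be a simple equilibrium state and let $\nu_n\to\nu$ be maximizing. Inequality \eqref{eq:subgrad} holds at any parameter. It shows that $(\lambda_\infty,\int\varphi\,d\nu)$ equals the gradient at $(q,0)$, and so does $(\lambda(\mu),\int\varphi\,d\mu)$. Hence $\nu=\mu$ and $\lambda(\nu_n)\to\lambda(\mu)$. This completes the proof of Theorem~\ref{thm:C}. \qed

\section{Proofs of Theorem \ref{thm:A} and Corollary \ref{cor:D}}\label{sec:A}

\begin{prop}\label{prop:pos}
Let $\bA$ consist of one $1$-typical fiber-bunched cocycle, or of some of the powers $\A^{\wedge k}$, $1\le k<d$, of a typical one. Then $\bA$ is transverse, and every $q\in(0,\infty)^r$ is stable.
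\end{prop}

\begin{proof}
Let $p,p'$ be periodic, and let $\pi$ be a common period of $p,p',p_0$. Viewed on the alphabet of words of length $\pi$, the cocycle $\A^\pi$ over $\sigma^\pi$ satisfies the same hypotheses as $\A$. Apply (T1) to it, with $I=p[-n,0)$, $J=p'[0,n)$ and $n\in\pi\N$. One word $K$, of length divisible by $\pi$, works for infinitely many $n$. By bounded distortion, the point $z$ with the past of $p$ and the future $Kp'_0p'_1\dots$ satisfies \eqref{eq:transverse}.

Now let $q\in(0,\infty)^r$ and put
\[
w(I)=\max_{x\in[I]}e^{S_x\psi[0,|I|]}\prod_j\|\A_j(I)\|^{q_j}.
\]
By (T1) and (T2), the unique equilibrium state $\mu$ satisfies $\mu[I]\asymp e^{-|I|P(q)}w(I)$. By Theorem~\ref{thm:C}(3), we must show that $\mu$ is simple. We compare two Gibbs weights, as is done for one-step cocycles in \cite{Mor}.

Suppose that $\lambda_1(\mu,\A_j)=\lambda_2(\mu,\A_j)$. Define $w'\le w$ by replacing $\|\A_j(I)\|$ with $\|\A_j^{\wedge2}(I)\|^{1/2}$. Then $w'$ is submultiplicative, and Jensen's inequality gives
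\[
\sum_{|I|=n}w'(I)\ge e^{nF_q(\mu)}=e^{nP(q)}.
\]
So the functions $g_n(x)=w'(x[0,n))/w(x[0,n))\in[0,1]$ have $\int g_n\,d\mu\ge c$. For any word $J$ and $0\le i\le n-|J|$,
\[
\int g_n\cdot1_{[J]}\circ\sigma^i\,d\mu\le Ce^{-nP(q)}\sum_{|I|=i}\ \sum_{|I'|=n-i-|J|}w(I)w'(J)w(I')\le Ce^{-|J|P(q)}w'(J).
\]
Average over $i$ and let $n\to\infty$. The mean ergodic theorem gives $c\mu[J]\le Ce^{-|J|P(q)}w'(J)$. Thus $w\le Cw'$. For $J=p_0[0,n)$, bounded distortion then shows that $\Gamma(\A_j^n(p_0))$ is bounded. This is impossible, since the eigenvalues at $p_0$ have distinct moduli.
\end{proof}

\begin{prop}\label{prop:zero}
Let $\A$ be fiber-bunched and $1$-typical. Then $q=0$ is stable for every tuple formed from the cocycles $\A^{\wedge k}$, $1\le k<d$.
\end{prop}

\begin{proof}
Maximizing sequences converge to the unique equilibrium state $\mu_0$ of $\psi$ \cite{Bow}, which is simple by (T3). Let $\nu$ be ergodic with $|\lambda_1(\nu,\A^{\wedge k})-\lambda_1(\mu_0,\A^{\wedge k})|>\delta$. By the Shannon--McMillan--Breiman theorem, the ergodic theorems and bounded distortion, the deviation set in (T3) contains $e^{n(h_\nu-o(1))}$ cylinders of length $n$ on which the Birkhoff average of $\psi$ is $\int\psi\,d\nu+o(1)$. By the Gibbs property of $\mu_0$, its measure is at least $e^{n(F_0(\nu)-P(0)-o(1))}$. So $F_0(\nu)\le P(0)-c(\delta)$.

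Along a maximizing sequence, the total weight of such ergodic components therefore tends to $0$, for every $\delta>0$. Hence $\lambda(\nu_n)\to\lambda(\mu_0)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
The set of stable parameters is open, and it contains $[0,\infty)$ by the two propositions. Let $(t_c,+\infty)$ be its component containing $0$. Items (1), (2) and (4) follow from Theorem~\ref{thm:C}(1) and (2). A finite $t_c$ is not stable, so (3) follows from Theorem~\ref{thm:C}(4).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:D}]
For (1), apply Theorem~\ref{thm:C}(1) to $(\A^{\wedge k})_{1\le k<d}$ at $q=0$, where $m=1$, with $\varphi=\log|\det\A|$. The partial derivatives of the pressure at $q=(t,0,\dots,0)$, $s=0$, are the sums $\sum_{i\le k}\lambda_i(\mu_t,\A)$ for $1\le k\le d$. They are analytic in $t$.

For (2), let $k<s<k+1$. Apply Proposition~\ref{prop:pos} and Theorem~\ref{thm:C} to $(\A^{\wedge k},\A^{\wedge(k+1)})$ at $q=(k+1-s,s-k)$. If $k=0$, omit the first cocycle. If $k=d-1$, treat the second as the additive potential $(s-k)\log|\det\A|$.
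\end{proof}

\section{Proof of Theorem \ref{thm:B}}\label{sec:B}

In dimension two, a uniform gap between the exponents forces their convergence along maximizing sequences. Typicality is not needed for this.

\begin{prop}\label{prop:planar}
Let $\A:\Sigma\to\GL(2,\R)$ be fiber-bunched. A parameter $t$ is stable if and only if every maximizing sequence satisfies
\begin{equation}\label{eq:unifgap}
\liminf_{n\to\infty}\big(\lambda_1(\nu_n,\A)-\lambda_2(\nu_n,\A)\big)>0 .
\end{equation}
If $|\det\A|\equiv1$, this is also equivalent to $P(t)>P(t-1)$.
\end{prop}

\begin{proof}
Replacing $\A$ by $|\det\A|^{-1/2}\A$ and $\psi$ by $\psi+\frac t2\log|\det\A|$ changes neither $F_t$ nor the two conditions. So we assume $|\det\A|\equiv1$, and the exponents are $\pm\lambda(\nu)$. Stability clearly implies \eqref{eq:unifgap}. If $P(t)=P(t-1)$, a maximizing sequence for $t-1$ is maximizing for $t$ and has $\lambda(\nu_n)\to0$, so \eqref{eq:unifgap} fails.

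It remains to prove stability when $2\ep:=P(t)-P(t-1)>0$. Every invariant $\nu$ satisfies
\begin{equation}\label{eq:deficit}
P(t)-F_t(\nu)\ge2\ep-\lambda(\nu).
\end{equation}
For $t>0$ we conclude by Theorem~\ref{thm:C}(3). For $t\le0$ we shall find $\omega(M)\to0$ such that all invariant $\nu$ satisfy
\begin{equation}\label{eq:key}
\int\phi_{M^2}\,d\nu-\lambda(\nu)\le\frac{2\kappa}\ep\big(P(t)-F_t(\nu)\big)+\omega(M).
\end{equation}
This suffices. Indeed, if $\nu_n\to\nu$ is maximizing, then $\lambda(\nu)\le\int\phi_{M^2}\,d\nu\le\liminf\lambda(\nu_n)+\omega(M)$. With upper semi-continuity this gives $\lambda(\nu_n)\to\lambda(\nu)$, and $\lambda(\nu)\ge2\ep$ by \eqref{eq:deficit}.

\smallskip\noindent\emph{Partition sums.}
Put $w_s(I)=\|\A(I)\|^s\max_{x\in[I]}e^{S_x\psi[0,|I|]}$. For $s\le0$,
\begin{equation}\label{eq:Z}
\sum_{|I|=n}w_s(I)\le Ce^{nP(s)} .
\end{equation}
To see this, choose words of length $n$ independently, with probabilities proportional to $w_s$. Join them by connecting words of a fixed length $k$, and average the resulting measure over $n+k$ shifts. As the norm is submultiplicative and $s\le0$, this measure $\nu$ has $(n+k)F_s(\nu)\ge\log\sum w_s(I)-C$.

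\smallskip\noindent\emph{Pliss times.}
It is enough to prove \eqref{eq:key} for ergodic $\nu$. If $\lambda(\nu)\le\ep$, it follows from \eqref{eq:deficit}, so let $\lambda(\nu)>\ep$. Let $f(x)$ be the logarithmic expansion of $\A(x)$ along the top Oseledets line, and let
\[
H=\{x:\ S_xf[0,n]\ge\ep n\text{ for all }n\ge0\}.
\]
For almost every $x$, the sequence $y_n=S_xf[0,n]-\ep n$ tends to $+\infty$. The visits to $H$ are the times $n$ with $y_n=\min_{i\ge n}y_i$. In particular $\nu(H)>0$. By Lemma~\ref{lem:tri},
\begin{equation}\label{eq:pliss}
\|\A^n(x)\|\le Ce^{S_xf[0,n]}\qquad(x\in H,\ n\ge0).
\end{equation}
Here and below, $C$ does not depend on $\nu$ or $M$. If $a<b$ are consecutive visits, then $y_b=\min_{i>a}y_i\le y_a+\kappa$. Hence
\begin{equation}\label{eq:exc}
\|\A_x[a,b]\|\le Ce^{\ep(b-a)} .
\end{equation}
Call such an interval $[a,b)$ \emph{long} if $b-a\ge M$. Let $\beta$ be the measure of the set of points for which $0$ lies in a long interval.

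\smallskip\noindent\emph{Long intervals are rare.}
Fix $\eta>0$. For large $n$, on a subset $H_n\subset H$ of measure at least $\nu(H)/2$, the long intervals contained in $[0,n)$ have total length at least $(\beta-\eta)n$. For $x\in H_n$, cut $I=x[0,n)$ at their endpoints. This gives $l\le2n/M+1$ words $I_1,\dots,I_l$, each starting at a visit to $H$. By \eqref{eq:pliss} and bounded distortion,
\[
\prod_i\|\A(I_i)\|\le C^le^{S_xf[0,n]}\le C^l\|\A(I)\|.
\]
Since $t\le0$, it follows that $w_t(I)\le C^l\prod_iw_t(I_i)$. For the words coming from long intervals, \eqref{eq:exc} gives $w_t(I_i)\le Ce^{\ep|I_i|}w_{t-1}(I_i)$.

The long intervals can be placed in at most $\big(\sum_{i\le n/M}\binom{n+1}i\big)^2$ ways. For each placement we sum over the $I_i$ by \eqref{eq:Z}, using $P(t-1)+\ep=P(t)-\ep$. This gives
\[
\sum_{|I|=n,\ [I]\cap H_n\ne\emptyset}w_t(I)\le\exp n\big(P(t)-\ep(\beta-\eta)+\omega_1(M)+o(1)\big),
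\]
where $\omega_1(M)\to0$ does not depend on $\nu$. By the Shannon--McMillan--Breiman theorem and the ergodic theorems, the left side is at least $e^{n(F_t(\nu)-o(1))}$. Therefore
\[
\ep\beta\le P(t)-F_t(\nu)+\omega_1(M).
\]

If $0$ is not in a long interval, there is a visit to $H$ in $[0,M]$. Then \eqref{eq:pliss} gives $\log\|\A^n(x)\|-S_xf[0,n]\le2\kappa M+C$. At any point, this difference is at most $2\kappa n$. Integrating with $n=M^2$, we bound the left side of \eqref{eq:key} by $2\kappa\beta+(2\kappa M+C)/M^2$. This proves \eqref{eq:key}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
The function $P$ is convex and nondecreasing. On $(t_c,+\infty)$ it is analytic, with $P'(t)=\lambda_1(\mu_t,\A)>0$. If $t_c$ is finite, it is not stable, so $P(t_c)=P(t_c-1)$ by Proposition~\ref{prop:planar}. Hence $P$ is constant on $(-\infty,t_c]$. An equilibrium state $\mu$ at $t<t_c$ satisfies $P(t_c)\ge F_{t_c}(\mu)=P(t_c)+(t_c-t)\lambda(\mu)$, so $\lambda(\mu)=0$.
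\end{proof}

\section{Random matrix products}\label{sec:E}

In this section we prove Theorem~\ref{thm:E}. We cut at Pliss times again. For independent matrices this is the ladder decomposition of fluctuation theory \cite[Chapter XII]{Fel}. A random drift will make the resulting operator act on smooth functions.

The function $k$ is convex, nondecreasing, and constant on $(-\infty,t_0]$. It is analytic near $[0,\infty)$ by \cite{LeP,GL}. Fix $t\in(t_0,0)$. Choose $\ep>0$ such that $k(s)-k(s-1)>3\ep$ for all $s$ in a neighborhood of $t$ contained in $(-\infty,0)$, and fix such an $s$. Let $\|g_i\|\le e^\kappa$ and $G_n=g_n\cdots g_1$. By supermultiplicativity, $\EE\|G_n\|^{s'}\le e^{nk(s')}$ for all $s'\le0$. Taking $s'=s-1$, we get for every $D>0$
\begin{equation}\label{eq:slow}
\EE\big[\|G_n\|^s;\ \|G_n\|\le De^{2\ep n}\big]\le De^{n(k(s)-\ep)} .
\end{equation}

\subsection{A renewal operator}
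Let $\xi_1,\xi_2,\dots$ be independent of each other and of the $g_i$, with a common smooth density supported in $[\ep,2\ep]$. Identify a point of the projective line $\mathbb P^1$ with a unit vector $u$, and put
\[
Y_n=\log\|G_nu\|-\xi_1-\dots-\xi_n .
\]
For functions $h$ on $\mathbb P^1$, define $\B_0h=h$ and, for $n\ge1$,
\begin{align*}
\B_nh(u)&=\EE\big[\|G_nu\|^sh(G_nu);\ Y_i>0\text{ for }1\le i\le n\big],\\
\K_nh(u)&=\EE\big[\|G_nu\|^sh(G_nu);\ 0<Y_n\le Y_i\text{ for }1\le i\le n\big].
\end{align*}
Call the paths counted by $\B_n$ \emph{positive}. Cutting a positive path at the last minimum of $Y_1,\dots,Y_n$ gives $\B_n=\sum_{m=1}^n\K_m\B_{n-m}$. Hence $\K_{s,\zeta}=\sum_{n\ge1}e^{-\zeta n}\K_n$ satisfies, on nonnegative functions,
\begin{equation}\label{eq:renewal}
\sum_{m\ge0}\K_{s,\zeta}^m=\sum_{n\ge0}e^{-\zeta n}\B_n .
\end{equation}

On a positive path $\|G_iu\|\ge e^{\ep i}$, so $\|G_i\|\le C\|G_iu\|$ by Lemma~\ref{lem:tri}. In particular $\|\B_n1\|_\infty\le Ce^{nk(s)}$. On the paths counted by $\K_n$ we also have $Y_n\le Y_1\le\kappa$, so $\|G_n\|\le Ce^{2\ep n}$ and \eqref{eq:slow} applies.

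Write $\K_nh(u)=\EE[\pi_n(u)\|G_nu\|^sh(G_nu)]$, where $\pi_n(u)$ is the probability of the defining event given $g_1,\dots,g_n$. It is a smooth function of the $n$ increments of $\log\|G_iu\|$, with partial derivatives bounded independently of $n$. Where $\pi_n(u)=0$, also $\pi_n'(u)=0$. Where $\pi_n(u)>0$, we have $|\partial_u\log\|G_iu\||\le\|G_i\|/\|G_iu\|\le C$, so $|\pi_n'(u)|\le Cn$. At such points the projective derivative of $G_n$ is $\|G_nu\|^{-2}\le e^{-2\ep}$.

By \eqref{eq:slow}, the norm of $\K_n$ on $C^1(\mathbb P^1)$ is thus at most $Cne^{n(k(s)-\ep)}$. Replacing $s$ by a nearby complex $s'$ multiplies this bound by at most $Ce^{\kappa n|s'-s|}$. So $\K_{s',\zeta}$ is holomorphic near $(s,k(s))$. Moreover, $\K:=\K_{s,k(s)}$ satisfies
\begin{equation}\label{eq:LY}
|(\K h)'|\le e^{-2\ep}\K|h'|+C\|h\|_\infty .
\end{equation}

\begin{lem}\label{lem:radius}
$\lim_m\|\K^m1\|_\infty^{1/m}=1$.
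\end{lem}

\begin{proof}
We first show that
\begin{equation}\label{eq:cover}
\EE\|G_n\|^s\le C\sum_{m=0}^ne^{m(k(s)-\ep)}\|\B_{n-m}1\|_\infty .
\end{equation}
One of the two coordinate vectors $u$ has $\|G_n\|\le2\|G_nu\|$. For this $u$ we find $m\le n$ such that $Y_i>Y_m$ for $m<i\le n$, and
\[
\|G_m\|\le C\|G_mu\|\le Ce^{2\ep m}.
\]
If $Y_n\le0$, take $m=n$. Otherwise let $l$ be the last time with $Y_l\le0$, and let $m$ be the last minimum of $Y$ on $(l,n]$. Then $0<Y_m\le\kappa$. Put $G'=G_nG_m^{-1}$, $a=\|G_nu\|$ and $b=a/\|G_mu\|\le a$. Lemma~\ref{lem:tri} gives $\|G'\|\le Cb$. In the frames of that lemma, the off-diagonal entry of $G_m=G'^{-1}G_n$ is $O(a/b+b/a)=O(\|G_mu\|)$. So $m$ is as required. Now $\|G_n\|^s\le C\|G_m\|^s(\|G_nu\|/\|G_mu\|)^s$. Summing over $u$ and $m$, and using independence and \eqref{eq:slow}, gives \eqref{eq:cover}.

Let $r(\zeta)=\lim_m\|\K_{s,\zeta}^m1\|_\infty^{1/m}$, which is finite for $\zeta>k(s)-\ep$. By \eqref{eq:renewal}, $r(\zeta)\le1$ for $\zeta>k(s)$. If $r(\zeta)<1$ for some $\zeta<k(s)$, then $\|\B_n1\|_\infty\le Ce^{\zeta n}$, which contradicts \eqref{eq:cover}. Finally, $\log r$ is convex by H\"older's inequality, hence continuous. So $r(k(s))=1$.
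\end{proof}

\subsection{The leading eigenvalue}

\begin{lem}\label{lem:irred}
Let $h\ge0$ be a nonzero $C^1$ function with $\K h=h$. Let $\nu$ be a nonzero finite positive measure with $\K^*\nu=\nu$. Then $\nu(h)>0$.
\end{lem}

\begin{proof}
Let $\Lambda$ be the support of the stationary measure on $\mathbb P^1$, which is unique by Furstenberg's theorem. This set is invariant and infinite, and every nonempty closed invariant set contains it. Fix two points of $\Lambda$. For any $G_n$, one of them, $v$, has $\|G_nv\|\ge c\|G_n\|$. So a positive path of length $n$ ends within $C(\|G_nu\|\|G_nv\|)^{-1}\le Ce^{-2\ep n}$ of $\Lambda$. If $h$ vanished on $\Lambda$, we would get $h=\K^mh\le Ce^{-2\ep m}\|\K^m1\|_\infty\to0$. Hence the open set $\{h>0\}$ meets $\Lambda$.

The points from which this set cannot be reached form a closed invariant set, which must then be empty. By compactness there is $N$ such that from any point, $\{h>0\}$ is reached within $N$ steps with positive probability. In $N$ steps, $Y$ drops by at most $D=N(\kappa+2\ep)$.

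By \eqref{eq:renewal}, $\sum_ne^{-nk(s)}\nu(\B_n1)=\infty$. By \eqref{eq:slow}, the paths with $Y_n\le D$ contribute a finite amount. So for some $n$, the positive paths with $Y_n>D$ have positive weight. Continuing them into $\{h>0\}$ gives $\nu(\B_{n'}h)>0$ for some $n'$. By \eqref{eq:renewal}, $\nu(h)=\nu(\K^mh)>0$ for some $m$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:E}]
Iterating \eqref{eq:LY} gives
\[
\|(\K^mh)'\|_\infty\le e^{-2\ep m}\|\K^m1\|_\infty\|h'\|_\infty+C_m\|h\|_\infty .
\]
By Lemma~\ref{lem:radius} and Hennion's theorem \cite{Hen}, $\K$ has spectral radius $1$ on $C^1$ and essential spectral radius at most $e^{-2\ep}$. An eigenfunction $h$ with eigenvalue of modulus one has $|h|\le\K^m|h|$ for all $m$. So $(z-\K)^{-1}1$ is unbounded as $z\downarrow1$, and $1$ is a pole of the resolvent, of some order $l$. The operator
\[
Q=\lim_{z\downarrow1}(z-1)^l(z-\K)^{-1}
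\]
is positive, nonzero and of finite rank, and $\K Q=Q\K=Q$.

Apply Lemma~\ref{lem:irred} to $h=Q1$ and $\nu=Q^*\delta_u$, where $h(u)>0$. It gives $Q^2\ne0$. Hence $l=1$, and $Q$ is the spectral projection. The nonnegative functions in its real range form a closed, pointed, generating cone. If the range had dimension at least two, this cone would have a nonzero boundary point $h$. There would be a nonzero functional $\chi$, nonnegative on the cone, with $\chi(h)=0$. Then $\nu=\chi\circ Q$ would contradict Lemma~\ref{lem:irred}. So $1$ is a simple isolated eigenvalue.

At $s=t$, this eigenvalue continues to an analytic eigenvalue $\varrho(s,\zeta)$ of $\K_{s,\zeta}$ near $(t,k(t))$. With $h,\nu$ the eigenvectors at $s=t$,
\[
\partial_\zeta\varrho(t,k(t))=-\frac1{\nu(h)}\sum_{n\ge1}ne^{-nk(t)}\nu(\K_nh)\le-1 .
\]
For every real $s$ near $t$, we have shown that $1$ is an eigenvalue of $\K_{s,k(s)}$. As $k$ is continuous, $\varrho(s,k(s))=1$. By the implicit function theorem, $k$ is analytic at $t$.
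\end{proof}

\section{Examples}\label{sec:ex}

All cocycles in this section are one-step. We write $B=\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)$.

\begin{ex}[No phase transition, but no Gibbs measure]\label{ex:gibbs}
Let $\Lambda>1$ and $M=\operatorname{diag}(\Lambda,\Lambda^{-1})$. On the full shift on $\{1,2,3\}$ take the matrices $M,M^{-1},B$, and let $\psi=0$. The cocycle is $1$-typical, because $B$ has no zero entry. We show that $t_c=-\infty$, and that there is no Gibbs measure for $t<-\log3/\log\Lambda$.

Let $t\le0$. The entries of $B$ are at least $1$, and those of $M^k$ add up to at least $2$. So a product containing $b$ factors $B$ has norm at least $2^b$, and $P(t)\le\log(2+2^t)$. On the other hand, the words in $1,2$ with product $\mathrm{Id}$ have generating function $(1-4z^2)^{-1/2}$. Hence
\[
\sum_Iz^{|I|}\|\A(I)\|^t\ge\sum_{b\ge1}\big(z\|B\|^t(1-4z^2)^{-1/2}\big)^b,
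\]
which diverges for some $z<1/2$. By \eqref{eq:Z}, $P(t)>\log2$. So $P$ does not attain its infimum, and $t_c=-\infty$ by Theorem~\ref{thm:B}.

Suppose that $\mu[I]\asymp e^{-|I|P(t)}\|\A(I)\|^t$. Then $\mu[1^n2^n]\le\mu[1^n]$ gives $-t\log\Lambda\le P(t)\le\log3$, as claimed.
\end{ex}

The next example uses the freezing on parabolic fixed points found in \cite{MQ}.

\begin{ex}[Arbitrarily many phase transitions]\label{ex:many}
Let $d,m\ge2$. In a plane $V\subset\R^d$ choose unit vectors $v_0,\dots,v_m$, no two of them parallel or orthogonal. Let $w_0=v_0$, and for $i\ge1$ let $w_i\in V$ be a unit vector orthogonal to $v_i$. Put $N_i=v_iw_i^*$. For large $\Lambda$ and $1\le i\le m$ define
\[
A_i=e^i(D_i+\Lambda N_i),\qquad\text{so that}\qquad A_i^n=e^{in}(D_i^n+n\Lambda N_i).
\]
Here $D_i$ is the identity on $V$. If $d\ge3$, it acts on $V^\perp$ by the scalar in $(0,1)$ which makes $\det A_i=1$.

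The matrices in $\SL(d,\R)$ at distance less than $2$ from $\Lambda N_0$ form an open set, which contains a matrix with distinct positive eigenvalues. From this set choose a fixed number of letters ``of type $0$'' which make the cocycle $1$-typical and generate a Zariski dense subgroup of $\SL(d,\R)$. The action on every exterior power is then strongly irreducible and proximal. Give all letters positive probabilities independent of $\Lambda$, with $p_i$ proportional to $e^{(m+2)i-i^2/2}$ for $i\ge1$. Let $\psi(x)=\log p_{x_0}$. We claim that
\[
P(t)=k(t)=\chi(t):=\max_{1\le i\le m}(\log p_i+it)\qquad(-m-2\le t\le-2).
\]

Jensen's inequality gives $P\le k$, and the fixed points give $P\ge\chi$. Cut any word into blocks, which are maximal runs of a letter $i\ge1$ or single letters of type $i=0$. A block of length $n$ has matrix $n\Lambda e^{in}(N_i+O(1/\Lambda))$. If a block of type $i$ follows one of type $j$, then $\langle w_i,v_j\rangle\ne0$. For large $\Lambda$, the block of type $i$ therefore maps a fixed small cone around $v_j$ into the one around $v_i$, and expands it by at least $cn\Lambda e^{in}$. Starting from $v_0$, we see that the norm of the word is at least the product of these numbers. Writing $p_I$ for the probability of $I$, we get
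\[
\sum_Ie^{-|I|\chi(t)}p_I\|\A(I)\|^t\le\sum_{b\ge1}\Big(C\sum_{n\ge1}(cn\Lambda)^{-2}\Big)^b<\infty
\]
for large $\Lambda$. Thus $k\le\chi$, which proves the claim.

The function $\chi$ has $m-1$ corners in this interval. So the number of phase transitions is unbounded in $\GL(2,\R)$, and in $\SL(d,\R)$ for each $d\ge3$. This disproves \cite[Conjecture 1.3]{Rush2}.
\end{ex}

One might hope that \eqref{eq:unifgap} characterizes stability in every dimension. It does not. The next example uses cancellation along heteroclinic connections, as in \cite[Appendix A]{BR}, staggered over the factors of a tensor product.

\begin{ex}[A uniform gap without equilibrium states]\label{ex:gap}
Let $\psi=0$. Let $\Sigma$ be the mixing subshift of finite type generated by the blocks which consist of $\mathsf g$ or $\mathsf g'$, either alone or followed by $\mathsf a^i\mathsf x\mathsf b^j\mathsf y\mathsf c^l$ with $i,j,l\ge1$. With $M=\operatorname{diag}(2,\frac12)$ and $U=\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$, assign $8\times8$ matrices by
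\begin{gather*}
\mathsf a\mapsto M\otimes M\otimes U,\qquad
\mathsf b\mapsto M\otimes M^{-1}\otimes M,\qquad
\mathsf c\mapsto M^{-1}\otimes M\otimes M,\\
\mathsf x\mapsto B\otimes\mathrm{Id}\otimes B,\qquad
\mathsf y\mapsto\mathrm{Id}\otimes B\otimes\mathrm{Id},\qquad
\mathsf g\mapsto\Lambda G,\qquad\mathsf g'\mapsto\Lambda G'.
\end{gather*}
Here $G,G'$ have all entries at least $1$ and make the cocycle $1$-typical, and $\Lambda$ is large. The product along $\mathsf a^i\mathsf x\mathsf b^j\mathsf y\mathsf c^l$ is
\[
X=M^{j-l}BM^i\otimes M^lBM^{i-j}\otimes M^{j+l}BU^i .
\]
Its factors have norms comparable to $2^{i+|j-l|}$, $2^{l+|i-j|}$ and $i2^{j+l}$. Put $\chi=\frac43\log2$ and $\delta=|i-j|+|j-l|$. For a block of length one, put $X=\mathrm{Id}$, $i=1$ and $\delta=0$. Every block $W$ then satisfies
\begin{gather*}
\omega(W):=\log(\Lambda\|X\|)-\chi|W|\ge\log(\Lambda i)+\tfrac13\delta\log2-C,\\
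\Gamma(X)\ge\tfrac23|W|\log2-C(1+\delta).
\end{gather*}
For large $\Lambda$ we have $\omega\ge1$ and $\sum_We^{-2\omega(W)}<1$.

All matrices are nonnegative, and $G,G'$ dominate the matrix of ones. So the norm of a concatenation of blocks is at least $c\prod(\Lambda\|X\|)$. Apart from the fixed points $\mathsf a,\mathsf b,\mathsf c$, whose top exponents exceed $\chi$, every ergodic measure is carried by such concatenations. Abramov's formula and Jensen's inequality thus give $F_t(\nu)<t\chi$ for all $\nu$ and all $t\le-2$. The periodic orbits with $i=j=l\to\infty$ have $\lambda_1\to\chi$. So for $t\le-2$ we have $P(t)=t\chi$, and there is no equilibrium state. In particular $t$ is not stable.

The same bounds, with the submultiplicativity of $\|\cdot^{\wedge2}\|$, give $\lambda_1\ge\chi$ and
\[
\lambda_1-\lambda_2\ge\tfrac23\log2-C(\lambda_1-\chi)
\]
for every invariant measure. For $t<-2$ we have $F_t\le t\chi+(t+2)(\lambda_1-\chi)$. So maximizing sequences have $\lambda_1\to\chi$, and they satisfy \eqref{eq:unifgap}.
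\end{ex}

\end{document}
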